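# Refined curve counting beyond toric surfaces: lambda classes and the Göttsche–Shende conjectures

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bousseau proved that, on a toric surface, the generating series of log Gromov–Witten invariants with a lambda class is a Block–Göttsche refined tropical count. He asked whether this extends to other surfaces, with the $\chi_y$-genus invariants of Göttsche and Shende in place of the tropical count. We prove this for sufficiently ample classes on every surface with $p_g=0$, relative to any simple normal crossings divisor, and for family invariants when $p_g>0$. We also prove the Göttsche–Shende vanishing conjecture on every surface, and the conjectured equality of the Göttsche–Shende and Block–Göttsche invariants on smooth toric surfaces. The main new tool is an $S_3$-symmetry for Euler characteristics on Hilbert schemes of points.

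## 1. Introduction

### 1.1 Known results

Let $\Delta$ be a balanced collection of vectors in $\mathbb Z^2$, and suppose $g_0=m+1-|\Delta|\ge0$. Let $N_g^{\Delta,m}$ be the connected genus $g$ log Gromov–Witten invariant of the associated toric surface, with contact orders $\Delta$, with $m$ point conditions, and with the insertion $(-1)^{g-g_0}\lambda_{g-g_0}$. Bousseau [B1] proved

$$\sum_{g\ge g_0}N_g^{\Delta,m}u^{2g-2+|\Delta|}=N^{\Delta,m}_{\rm trop}(e^{iu})\,\big(2\sin\tfrac u2\big)^{2g_0-2+|\Delta|},\tag{1}$$

where $N^{\Delta,m}_{\rm trop}$ is the refined tropical count of Block and Göttsche [BG].

Göttsche and Shende [GS1] defined refined counts on any surface, using $\chi_y$-genera of relative Hilbert schemes. Bousseau asked whether (1) extends to general surfaces with these invariants on the right. He observed that it does for K3 and abelian surfaces, where both sides had been computed.

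Formula (1) has since been extended to descendants [KSU], and to relative or ordinary invariants of some toric surfaces [B2, AB, DN]. For non-toric surfaces, Argüz and Bousseau [AB] take the Gromov–Witten side as a definition and conjecture a sheaf-theoretic interpretation.

Göttsche and Shende conjectured a vanishing property for their invariants, a product formula, and equality with the refined Severi degrees. They proved the first two when the canonical class is numerically trivial [GS1, GS2]. The third was known at $y=0,1$ and in small cases [GS1, BG]; see also [NPS]. Maulik and Ranganathan [MR] recently interpreted the tropical counts by unrefined stable pairs, and describe the $\chi_y$ interpretation as still partially conjectural.

### 1.2 The invariants

Let $S$ be a smooth complex projective surface with canonical bundle $K$. Let $L$ be a line bundle and $\delta\ge0$ an integer. Put

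$$p_a=1+\tfrac12(L^2+K\cdot L),\qquad g_0=p_a-\delta .$$

We write tensor products of line bundles multiplicatively. For a bundle $V$ with Chern roots $v_j$, put $\Lambda_{-x}V=\sum_i(-x)^i\Lambda^iV$ and $e_\xi(V)=\prod_j(\xi+v_j)$.

**Göttsche–Shende invariants.** For a linear system $\mathbb P^\delta\subset|L|$, the relative Hilbert scheme $\mathcal C^{[n]}\subset S^{[n]}\times\mathbb P^\delta$ is the zero scheme of a section of $V=L^{[n]}\boxtimes\mathcal O(1)$. Put

$$\chi_{-y}(\mathcal C^{[n]})=\chi\Big(S^{[n]}\times\mathbb P^\delta,\ \Lambda_{-y}\Omega\otimes\frac{\Lambda_{-1}V^\vee}{\Lambda_{-y}V^\vee}\Big).$$

This makes sense for every $(S,L,\delta)$. It is the Hirzebruch genus of $\mathcal C^{[n]}$ when that scheme is smooth of dimension $n+\delta$. Following [GS1], define $\mathsf n^i_\delta(y)$ by

$$\sum_n\chi_{-y}(\mathcal C^{[n]})z^n=\big((1-z)(1-yz)\big)^{p_a-1}\sum_{i\ge0}\mathsf n^i_\delta(y)\,Q^i,\qquad Q=\frac z{(1-z)(1-yz)} .$$

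The Göttsche–Shende invariant is $\mathrm{GS}_\delta(y)=y^{-\delta}\mathsf n^\delta_\delta(y)$.

**Gromov–Witten invariants.** Assume $L\neq\mathcal O$. Let $S$ be the fibre over $0$ of a smooth projective family $\mathcal S\to B$, where $B$ is a smooth variety, possibly a point. Let $\mathcal H$ be the Hilbert scheme of effective divisors in the fibres. Call $\mathbb P^\delta\subset|L|$ *regular* if $\mathcal H$ is smooth along $\mathbb P^\delta$ of the expected dimension $\dim B+p_a-1-K\cdot L$. It then has a dual class $[\mathbb P^\delta]\in H^*_c(\mathcal H)$.

Regularity holds if $H^1(L)=0$ and the composite $T_0B\to H^1(T_S)\xrightarrow{c_1(L)}H^2(\mathcal O_S)$ is surjective. Indeed, $T_0B$ then surjects onto each obstruction space $H^1(\mathcal O_C(C))\subset H^2(\mathcal O_S)$. So when $p_g=0$ and $H^1(L)=0$, we can take $B$ to be a point.

If $B$ is a point, let $D=\sum D_i$ be a simple normal crossings divisor on $S$, possibly empty. Otherwise take $D=\emptyset$. Let $\overline M^\bullet_g$ be the space of genus $g$ stable log maps to the fibres, with unordered contact points of order one along $D$. Domains may be disconnected, but no connected component is contracted. Taking the image divisor gives a morphism $\operatorname{div}\colon\overline M^\bullet_g\to\mathcal H$. Define

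$$\mathrm{GW}_g=\int_{[\overline M^\bullet_g]^{\rm vir}}(-1)^{g-g_0}\lambda_{g-g_0}\,\operatorname{div}^*[\mathbb P^\delta].$$

If $B$ is a point and $H^1(\mathcal O_S)=0$, the insertion $\operatorname{div}^*[\mathbb P^\delta]$ is equivalent to $\dim|L|-\delta$ point insertions [KT].

### 1.3 Results

**Theorem A.** *Let $\mathbb P^\delta\subset|L|$ be regular. Suppose that all its members are reduced, and that none contains a component $D_i$ with $-K\cdot D_i\le1$. Then*

$$\sum_{g\ge g_0}\mathrm{GW}_g\,u^{2g-2-K\cdot L}=\mathrm{GS}_\delta(e^{iu})\,\big(2\sin\tfrac u2\big)^{2g_0-2-K\cdot L}.$$

*In particular, this holds for every $S$ with $p_g=0$, every $D$, every $\delta$-very ample $L$ with $H^1(L)=0$, and a general $\mathbb P^\delta$.*

For the last sentence, the members of a general $\mathbb P^\delta$ are reduced by [KST, Proposition 2.1], and containing $D_i$ imposes at least $\delta+1$ linear conditions.

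**Theorem B.** *For every $(S,L,\delta)$ we have $\mathsf n^i_\delta(y)=0$ for all $i>\delta$. Moreover,*

$$\sum_{\delta\ge0}\mathrm{GS}_\delta(y)\Big(\frac{y\,\xi}{(1-y)^2}\Big)^{\delta}=\frac{(1+\xi)^{\chi(L^{-1})}}{(1-y)^{L^2}}\sum_{n\ge0}y^n\int_{S^{[n]}}\frac{c(\Omega_{S^{[n]}})\,e_\xi(L^{[n]})}{e_{1+\xi}((LK)^{[n]})}.\tag{2}$$

The first statement is the vanishing conjecture of [GS1]. Their conjectured refinement of the Göttsche–Yau–Zaslow formula follows (Corollary 4).

For toric $S$ and nef $L\ne\mathcal O$, let $\mathrm{BG}_\delta(y)$ be the refined Severi degree of [BG]. It is the refined count of possibly reducible tropical curves of genus $g_0$ through $\dim|L|-\delta$ general points, with the Newton polygon of $L$ and with ends of weight one.

**Theorem C.** *Let $S$ be toric and $L\neq\mathcal O$ nef. Suppose some $\mathbb P^\delta\subset|L|$ consists of reduced curves containing no boundary curve of negative self-intersection. Then*

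$$\mathrm{BG}_\delta(y)=\mathrm{GS}_\delta(y).$$

*This holds whenever $L$ is $\delta$-very ample, and for $(\mathbb P^2,\mathcal O(d))$ whenever $\delta\le2d-2$.*

These are the ranges conjectured in [BG] and [GS1].

Theorem A does not treat higher contact orders or systems with non-reduced members, both of which (1) allows on toric surfaces. For $p_g>0$ it needs a family in which $\mathbb P^\delta$ is regular. Theorem B has no hypotheses.

### 1.4 Method

The variable $y$ is a K-theoretic weight in $\mathrm{GS}_\delta$, but it is a box-counting variable in the stable pairs theory of $S\times\mathbb C$. The conjectures of Nekrasov and Okounkov [NO] for the fivefold $K_S\times\mathbb C^2$ suggest that these two roles can be exchanged, as noted in [AB, MR]. We find and prove an exact form of this exchange in §§2–3, and deduce Theorem B in §4. Arbesfeld [Ar] used a related symmetry for other tautological series. Sections 5 and 6 prove Theorem A, using Pardon's MNOP theorem and a degeneration. Theorem C then follows from (1).

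## 2. A Macdonald polynomial identity

We use plethystic notation and the conventions of [GM]. Put $M=(1-q)(1-t)$, and let a bar invert $q$ and $t$. For a partition $\mu$, let $C_\mu$ be the set of monomials $q^it^j$ of its boxes, with $i,j\geq 0$. Let $W_\mu$ be the multiset of monomials $q^{\alpha+1}t^{-\ell}$ and $q^{-\alpha}t^{\ell+1}$, where $(\alpha,\ell)$ runs over the arm and leg lengths of the boxes. It is stable under $w\mapsto qt/w$. Put

$$\varepsilon_\mu=\prod_{c\in C_\mu}(-c),\qquad D_\mu=M\sum_{c\in C_\mu}c-1,\qquad n_\mu=\varepsilon_\mu\prod_{w\in W_\mu}(1-w).$$

The standard formula for the tangent character of $\operatorname{Hilb}(\mathbb C^2)$ reads

$$D_\mu\overline D_\mu=1-M\sum_{w\in W_\mu}w^{-1}.\tag{3}$$

**Proposition 1.** *The following element of $\mathbb Q(q,t)[[a,b,v]]$ is symmetric in $a$ and $b$:*

$$Y(a,b,v)=\operatorname{Exp}\Big[\frac{a(1-v)}M\Big]\sum_\mu b^{|\mu|}\prod_{w\in W_\mu}\frac{1-a/w}{1-w}\prod_{c\in C_\mu}\frac{1-vc}{1-avc}.$$

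At $v=0$ this follows from the $(q,t)$-Nekrasov–Okounkov formula of [CNO, RW].

*Proof.* Let $H_\mu$ be the modified Macdonald polynomials. They are orthogonal, with $(H_\mu,H_\mu)=n_\mu$, for the scalar product with reproducing kernel

$$\operatorname{Exp}[-XX'/M]=\sum_\mu H_\mu[X]H_\mu[X']/n_\mu .$$

Let $\tau_uf=f[X+u]$. Its adjoint $P_u$ is multiplication by $\operatorname{Exp}[-uX/M]$. Let $\mathsf d$, $\nabla$ and $\Delta_v$ act on $H_\mu$ by $|\mu|$, by $\varepsilon_\mu$, and by

$$\Delta_v(\mu)=\operatorname{Exp}[-vD_\mu/M]=\operatorname{Exp}[v/M]\prod_{c\in C_\mu}(1-vc),$$

respectively. Put $R^-_v=\nabla^{-1}\tau_v\nabla$, with adjoint $R^+_v=\nabla P_v\nabla^{-1}$. We use three known identities:

$$H_\mu[-X;q^{-1},t^{-1}]=\varepsilon_\mu^{-1}H_\mu[X;q,t],\tag{4}$$

$$\nabla P_1\tau_1H_\mu=\operatorname{Exp}[-XD_\mu/M],\tag{5}$$

$$\tau_u\Delta_v=\Delta_vR^-_{uv}\tau_u.\tag{6}$$

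The first two are in [GHT]. The third is the five-term relation of Garsia and Mellit [GM].

*Step 1: a symmetric kernel.* Put $A=P_1\tau_1$ and $A'=(qt)^{-\mathsf d}P_{qt}^{-1}\tau_1^{-1}$. We regard them as infinite matrices in the basis $H_\mu$. Since $A$ is self-adjoint, (5) shows that

$$\sigma_{\lambda\mu}:=(AH_\mu,H_\lambda)=H_\lambda[D_\mu]/\varepsilon_\lambda$$

is symmetric in $\lambda,\mu$. The coefficient of $H_\mu$ in $AH_\lambda$ is $\sigma_{\lambda\mu}/n_\mu$.

Apply the involution $f[X;q,t]\mapsto f[-X;q^{-1},t^{-1}]$ to (5). By (4), this gives

$$A'H_\mu=\varepsilon_\mu\nabla\operatorname{Exp}[X\overline D_\mu/M].$$

Also $H_\lambda[-\overline D_\mu]=\bar\sigma_{\lambda\mu}$, again by (4). So the coefficient of $H_\lambda$ in $A'H_\mu$ is $\varepsilon_\lambda\varepsilon_\mu\bar\sigma_{\lambda\mu}/n_\lambda$. The product of the two coefficients,

$$\kappa_{\lambda\mu}=\frac{\varepsilon_\lambda\varepsilon_\mu\,\sigma_{\lambda\mu}\bar\sigma_{\lambda\mu}}{n_\lambda n_\mu},$$

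is symmetric in $\lambda,\mu$. By the reproducing kernel and (3),

$$\sum_\lambda a^{|\lambda|}\kappa_{\lambda\mu}=\frac{\varepsilon_\mu}{n_\mu}\operatorname{Exp}\Big[\frac{aD_\mu\overline D_\mu}M\Big]=\operatorname{Exp}\Big[\frac aM\Big]\prod_{w\in W_\mu}\frac{1-a/w}{1-w}.$$

(This is a form of the vertex operator formula of [CNO].) Therefore

$$\operatorname{Exp}[v/M]\,Y(a,b,v)=\sum_{\lambda,\mu}a^{|\lambda|}b^{|\mu|}\kappa_{\lambda\mu}\frac{\Delta_v(\mu)}{\Delta_{av}(\mu)}=\operatorname{Tr}\big(b^{\mathsf d}\Delta_{av}^{-1}A\,a^{\mathsf d}A'\Delta_v\big).\tag{7}$$

*Step 2: commutation relations.* Identity (5) and its adjoint give

$$R_v^-A=A\Delta_v,\qquad AR_v^+=\Delta_vA .$$

Identity (6) and its adjoint give $\tau_1^{-1}\Delta_vR_v^-=\Delta_v\tau_1^{-1}$ and $P_{qt}^{-1}\Delta_v=R^+_{qtv}\Delta_vP_{qt}^{-1}$. By homogeneity, $x^{\mathsf d}R^+_v=R^+_{xv}x^{\mathsf d}$ and $R^-_vx^{\mathsf d}=x^{\mathsf d}R^-_{xv}$. Hence

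$$A'\Delta_vR_v^-=R_v^+\Delta_vA' .$$

*Step 3: moving around the trace.* In each trace below, the coefficient of any monomial $a^ib^jv^k$ is a finite sum. We may therefore use cyclicity:

$$\begin{aligned}
\operatorname{Tr}\big(b^{\mathsf d}\Delta_{av}^{-1}A\,a^{\mathsf d}A'\Delta_v\big)
&=\operatorname{Tr}\big(b^{\mathsf d}A\,a^{\mathsf d}(R_v^+)^{-1}A'\Delta_v\big)\\
&=\operatorname{Tr}\big(b^{\mathsf d}A\,a^{\mathsf d}\Delta_vA'(R_v^-)^{-1}\big)\\
&=\operatorname{Tr}\big(b^{\mathsf d}(R^-_{bv})^{-1}A\,a^{\mathsf d}\Delta_vA'\big)\\
&=\operatorname{Tr}\big(b^{\mathsf d}A\,\Delta_{bv}^{-1}a^{\mathsf d}\Delta_vA'\big)
=\sum_{\lambda,\mu}a^{|\lambda|}b^{|\mu|}\kappa_{\lambda\mu}\frac{\Delta_v(\lambda)}{\Delta_{bv}(\lambda)} .
\end{aligned}$$

Since $\kappa$ is symmetric, this is (7) with $a$ and $b$ exchanged. ∎

## 3. Triality on Hilbert schemes

For a line bundle $N$ on $S$, put $N_{(n)}=\det N^{[n]}\otimes(\det\mathcal O^{[n]})^{-1}$. Let $T_N$ be the rank $2n$ bundle on $S^{[n]}$ with fibres $\operatorname{Hom}(I_Z,\mathcal O_Z\otimes N)$. In K-theory,

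$$T_N=R\Gamma(N)-R\operatorname{Hom}(I_Z,I_Z\otimes N).$$

Thus $T_{\mathcal O}$ is the tangent bundle, and $T_K=\Omega_{S^{[n]}}$ by Serre duality. Grothendieck–Riemann–Roch gives $c_1(T_N)=c_1((N^2K^{-1})_{(n)})$.

Fix line bundles with $N_1N_2N_3=K$ and variables with $x_1x_2x_3=1$. Define

$$\Phi_{N_1,N_2}(x_1,x_2,h)=\sum_nx_2^n\,\chi\Big(S^{[n]},\,(N_2)_{(n)}\otimes\Lambda_{-x_1}T_{N_1}\otimes\frac{\Lambda_{-h}(L^{[n]})^\vee}{\Lambda_{-x_1h}((LKN_1^{-1})^{[n]})^\vee}\Big),$$

$$E_N(x,h)=(1-xh)^{\chi(NL^{-1})}(1-x)^{-\chi(N)} .$$

Put $h=e^{-s}$ and $\Pi=(1-x_1)(1-x_2)(1-x_1x_2)$. Define series $G_k=G_k^{N_1,N_2,N_3}(x_1,x_2)$ by

$$\Psi_{N_1,N_2,N_3}(x_1,x_2,h):=\frac{\Phi_{N_1,N_2}(x_1,x_2,h)}{E_{N_2}(x_2,h)\,E_{N_3}(x_1x_2,h^{-1})}=\sum_{k\ge0}\frac{G_k}{\Pi^k}\,s^k.\tag{8}$$

**Theorem 2 (triality).** *Each $G_k$ is a polynomial of degree at most $2k$ in each of $x_1$ and $x_2$. The rational function $G_k/\Pi^k$ is invariant under all permutations of the three pairs $(N_i,x_i)$.*

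*Proof.* *Step 1: exchange.* We claim that

$$E_{N_1}(x_1,h)\,\Phi_{N_1,N_2}(x_1,x_2,h)=E_{N_2}(x_2,h)\,\Phi_{N_2,N_1}(x_2,x_1,h)\tag{9}$$

in $\mathbb Q[h][[x_1,x_2]]$. Replace $(q,t,a,b)$ by $(q^{-1},t^{-1},b_1/qt,b_2/qt)$ in Proposition 1. It then says that

$$\operatorname{Exp}\Big[\frac{b_1(1-v)}M\Big]\sum_\mu b_2^{|\mu|}\prod_{w\in W_\mu}\frac{1-b_1/w}{1-w}\prod_{c\in C_\mu}\frac{1-v/c}{1-b_1v/(qtc)}\tag{10}$$

is symmetric in $b_1,b_2$.

Suppose $S$ is a disjoint union of toric surfaces, and linearize the line bundles. At a fixed point $p$, let $q,t$ be the cotangent characters, and put $b_i=x_iN_i|_p$ and $v=h/L|_p$. The subscheme at $p$ given by $\mu$ has structure sheaf with characters $C_\mu$, and the Hilbert scheme has cotangent characters $W_\mu$ there. By localization, the product of (10) over all $p$ is the equivariant version of the left side of (9). So (9) holds for such $S$.

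In general, $\operatorname{ch}T_N$ is the push-forward from $S^{[n]}\times S$ of a polynomial in the Chern classes of the universal ideal sheaf, of $N$ and of $S$. The induction of [EGL, §§3–4] therefore applies. It shows that each coefficient on either side of (9) is a universal polynomial in the eleven Chern numbers of $(S,L,N_1,N_2)$, for connected or disconnected $S$.

The Chern numbers of such data on $\mathbb P^2$ and $\mathbb P^1\times\mathbb P^1$ span $\mathbb Q^{11}$. Those of their disjoint unions are thus Zariski dense, and (9) follows for all $S$. Equivalently,

$$G_k^{N_1,N_2,N_3}(x_1,x_2)=G_k^{N_2,N_1,N_3}(x_2,x_1).\tag{11}$$

*Step 2: the pole at $x_1=1$.* By Riemann–Roch, the coefficient of $x_2^ns^k$ in $\Phi$ lies in $\mathbb Q[x_1,(1-x_1)^{-1}]$. Put $x_1=e^{-\epsilon}$. The Riemann–Roch integrand on $S^{[n]}$ is

$$U\cdot e_\epsilon(T_{N_1}^\vee)\,\frac{e_s(L^{[n]})}{e_{\epsilon+s}((LKN_1^{-1})^{[n]})},\tag{12}$$

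where $U$ is a power series in $\epsilon$, $s$ and cohomology classes, with constant term $1$. Give $\epsilon$ and $s$ degree one. The factor after $U$ is homogeneous of degree $2n=\dim S^{[n]}$. So the integral contains only monomials $\epsilon^js^k$ with $j+k\ge0$.

The coefficient of $s^k$ thus has a pole of order at most $k$ at $x_1=1$. The product of the two $E$-factors in (8) is a unit of $\mathbb Q[x_1][[x_2,s]]$. Hence $G_k\in\mathbb Q[x_1][[x_2]]$.

*Step 3: Serre duality.* The variety $S^{[n]}$ has even dimension and canonical bundle $K_{(n)}$. Apply Serre duality to the $n$-th term of $\Phi$, and use

$$\Lambda_{-x}V^\vee=(-x)^{\operatorname{rk}V}\det V^\vee\otimes\Lambda_{-1/x}V$$

on each of the three factors. The resulting scalar is $x_1^{2n}x_1^{-n}$. The resulting line bundle is induced by

$$N_2^{-1}\cdot(N_1^{-2}K)\cdot(N_1K^{-1})\cdot K=N_3 .$$

Thus $\Phi_{N_1,N_2}(x_1,x_2,h)=\Phi_{N_1,N_3}(x_1^{-1},x_1x_2,h^{-1})$, as series in $x_2$ with rational coefficients. This substitution exchanges the two $E$-factors in (8), sends $s$ to $-s$, and sends $\Pi$ to $-\Pi/x_1$. Hence

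$$G_k^{N_1,N_2,N_3}(x_1,x_2)=x_1^k\,G_k^{N_1,N_3,N_2}(x_1^{-1},x_1x_2).\tag{13}$$

*Step 4: conclusion.* Let $\Sigma\subset\mathbb Z_{\ge0}^2$ be the set of $(a,b)$ such that $x_1^ax_2^b$ occurs in $G_k$ for some ordering of the $N_i$. By (11) and (13), $\Sigma$ is stable under

$$(a,b)\mapsto(b,a)\qquad\text{and}\qquad(a,b)\mapsto(k+b-a,\,b).$$

Since coordinates are nonnegative, $|a-b|\le k$ on $\Sigma$. Applying this inequality to $(k+b-a,b)$ gives $a\le2k$. By symmetry $b\le2k$. This proves the first assertion.

The two symmetries are now identities of rational functions, so they can be composed. Let $\iota$ invert $x_1,x_2,x_3,h$; it commutes with permutations. By (11) and (13), $\Psi$ is invariant under $(12)$ and under $(23)\iota$. The cube of their product is $\iota$. So $\Psi$ is invariant under $(23)$ as well. ∎

## 4. Proof of Theorem B

For a line bundle $N$, define

$$\mathsf P_N(y,\xi)=(1+\xi)^{\chi(NL^{-1})}\sum_ny^n\int_{S^{[n]}}\frac{c(T_N^\vee)\,e_\xi(L^{[n]})}{e_{1+\xi}((LKN^{-1})^{[n]})}.$$

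**Lemma 3.** *We have $[\xi^\delta]\,\mathsf P_N=(1-y)^{L^2+N\cdot L-2\delta}\,\mathsf R_N^\delta(y)$, where*

$$\mathsf R^\delta_N(y)=\sum_{k=0}^\delta\binom{\chi(NL^{-1})}{\delta-k}(1-y)^{2\delta-2k}\,G_k^{N,\,KN^{-1},\,\mathcal O}(1,y)$$

*is a polynomial of degree at most $2\delta$.*

*Proof.* In (8), take $(N_1,N_2,N_3)=(N,KN^{-1},\mathcal O)$. Put $x_1=e^{-\epsilon}$, $x_2=y$ and $s=\epsilon\xi$. Let $\epsilon\to0$ in each coefficient of $y^n\xi^k$.

By (12), $\Phi$ tends to $(1+\xi)^{-\chi(NL^{-1})}\mathsf P_N$. Since $\chi(N_iL^{-1})-\chi(N_i)=p_a-1-N_i\cdot L$, the product of the $E$-factors tends to $(1-y)^{L^2+N\cdot L}$. The right side of (8) tends to $\sum_kG_k(1,y)\,\xi^k(1-y)^{-2k}$. Now compare coefficients of $\xi^\delta$. The degree bound comes from Theorem 2. ∎

*Proof of Theorem B.* Let $h=e^{-s}$ be the Chern character of $\mathcal O(-1)$ on $\mathbb P^\delta$. Riemann–Roch and the Euler sequence give

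$$\sum_n\chi_{-y}(\mathcal C^{[n]})z^n=[s^\delta]\ \frac1{1-y}\Big(\frac{s(1-yh)}{1-h}\Big)^{\delta+1}\Phi_{K,\mathcal O}(y,z,h).$$

Since $\chi(L^{-1})-\chi(\mathcal O)=p_a-1$, we have

$$E_{\mathcal O}(z,h)\,E_{\mathcal O}(yz,h^{-1})=\big((1-z)(1-yz)\big)^{p_a-1}\big(1+Q(1-h)(1-y/h)\big)^{\chi(L^{-1})}.$$

Write $\Psi_{K,\mathcal O,\mathcal O}(y,z,h)=\sum_k\psi_ks^k$. Then

$$\sum_i\mathsf n^i_\delta\,Q^i=[s^\delta]\ \frac1{1-y}\Big(\frac{s(1-yh)}{1-h}\Big)^{\delta+1}\big(1+Q(1-h)(1-y/h)\big)^{\chi(L^{-1})}\sum_k\psi_ks^k.\tag{14}$$

By Theorem 2, $\psi_k$ is a rational function of $z$ over $\mathbb Q(y)$. Its only poles on $\mathbb P^1$ are at $z=1$ and $z=1/y$, and they have order at most $k$. Because $N_2=N_3$, it is invariant under $z\mapsto1/(yz)$.

The function $Q$ generates the field of invariants of this involution, and has simple poles at these two points. So $\psi_k$ is a polynomial in $Q$ of degree at most $k$. By (11), its coefficient of $Q^k$ is

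$$\lim_{z\to1}\psi_k/Q^k=(1-y)^{-k}\,G_k^{\mathcal O,K,\mathcal O}(1,y).$$

Thus, in every factor of (14), the coefficient of $s^k$ is a polynomial in $Q$ of degree at most $k$. This proves that $\mathsf n^i_\delta=0$ for $i>\delta$.

Only the terms $(Qs)^k$ of each factor contribute to $Q^\delta s^\delta$. Hence

$$\mathsf n^\delta_\delta=(1-y)^\delta\sum_k\binom{\chi(L^{-1})}{\delta-k}(1-y)^{\delta-k}(1-y)^{-k}G_k^{\mathcal O,K,\mathcal O}(1,y)=\mathsf R^\delta_{\mathcal O}(y).\tag{15}$$

By Lemma 3, this is (2). ∎

**Example.** For plane quartics, the right side of (2) is

$$(1-y)^{-16}\big((1+\xi)^3+(3\xi^3-3\xi^2-21\xi-16)\,y+O(y^2)\big).$$

This gives $\mathsf n^1_1=3+21y+\cdots$, $\mathsf n^2_2=3+33y+\cdots$ and $\mathsf n^3_3=1+13y+\cdots$. These agree with the known refined Severi degrees.

For the next statement put $[d]_y=(y^{d/2}-y^{-d/2})/(y^{1/2}-y^{-1/2})$ and

$$\Gamma=\sum_{n\ge1}q^n\sum_{d\mid n}\frac nd\,[d]_y^2,\qquad\widetilde\Delta=q\prod_{n\ge1}(1-q^n)^{20}(1-yq^n)^2(1-y^{-1}q^n)^2 .$$

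**Corollary 4.** *There are universal series $B_1,B_2\in\mathbb Q[y^{\pm1}][[q]]$ such that, for all $(S,L)$,*

$$\sum_\delta\mathrm{GS}_\delta(y)\,\Gamma^\delta=\frac{(\Gamma/q)^{\chi(L)}\,B_1^{K^2}B_2^{K\cdot L}}{\big(q^{-1}\widetilde\Delta\,\partial_q\Gamma\big)^{\chi(\mathcal O_S)/2}}.$$

*Proof.* The right side of (2) is multiplicative under disjoint union. By [EGL], its logarithm is therefore linear in $\chi(L)$, $\chi(\mathcal O_S)$, $K^2$ and $K\cdot L$. The coefficients of the first two are determined by K3 and abelian surfaces, for which the formula is proved in [GS1, GS2]. ∎

## 5. Proof of Theorem A for $D=\emptyset$

We use the following theorem of Pardon [Pa, §1.4].

> Let $X\to B'$ be a smooth family of threefolds, not necessarily proper, over a smooth variety. Suppose $c_1(T_{X/B'})$ is nonnegative on every compact curve in a fibre. Let $\gamma$ be a compactly supported cohomology class on the space of compact 1-cycles in the fibres with $c_1$-degree $d$. Form the disconnected Gromov–Witten series and the stable pairs series
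> $$Z_{GW}=\sum_gu^{2g-2}\int_{[\overline M^\bullet_g(X/B')]^{\rm vir}}\gamma,\qquad Z_{PT}=\sum_n(-y)^n\int_{[P_n(X/B')]^{\rm vir}}\gamma .$$
> Then $Z_{PT}$ is rational in $y$, and $(-iu)^dZ_{GW}=y^{-d/2}Z_{PT}$ under $y=e^{iu}$.

The threefold $S\times\mathbb C$ need not satisfy the hypothesis on $c_1$. We therefore twist by a positive line bundle, and remove the twist at the end.

Let $\mathcal A$ be relatively ample on $\mathcal S$. Put $N=\mathcal A^k$, with $k$ so large that $NK^{-1}$ is relatively ample. Let $X\to B$ be the total space of $N$, and put $d=N\cdot L-K\cdot L$. The torus $T=\mathbb C^*$ scales the fibres of $N$ with character $\mathfrak t$. Put $t=c_1(\mathfrak t)$.

*Step 1: the correspondence holds for residues.* Let $\mathcal Z$ be the space of cycles in the fibres of $X$ with $\mathcal A$-degree $\mathcal A\cdot L$ and $c_1$-degree $d$. It is of finite type. Its $T$-fixed locus is homeomorphic to the corresponding part of $\mathcal H$.

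The group $H^*_{c,T}(\mathcal Z\setminus\mathcal Z^T;\mathbb Q)$ is killed by a power of $t$. So for large $j$, the class $t^j[\mathbb P^\delta]$ extends to a class $\gamma\in H^*_{c,T}(\mathcal Z)$.

In both theories, each equivariant integral of $\gamma$ is a rational multiple of $t^r$, where $r=j+g_0-1-N\cdot L\geq 0$. That multiple is the ordinary integral of $\gamma$ for the family

$$X\times_T(\mathbb C^{r+1}\setminus0)\longrightarrow B\times\mathbb P^r,$$

to which Pardon's theorem applies. By virtual localization [GP], the correspondence therefore holds for the two series of residues

$$\int_{[\text{fixed locus}]^{\rm vir}}\frac{[\mathbb P^\delta]}{e(N^{\rm vir})}\,\bigg|_{t=-1}.$$

From now on $Z_{GW}$ and $Z_{PT}$ denote these two series.

*Step 2: stable maps.* The fixed locus is $\overline M^\bullet_g$, and $N^{\rm vir}=R\pi_*f^*N\otimes\mathfrak t$. Put

$$\mathrm{GW}_g(N)=\int_{[\overline M^\bullet_g]^{\rm vir}}c_{g-g_0}(-R\pi_*f^*N)\,\operatorname{div}^*[\mathbb P^\delta].$$

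Then $\mathrm{GW}_g(\mathcal O)=\mathrm{GW}_g$. Since $-R\pi_*f^*N$ has rank $g-1-N\cdot L$,

$$Z_{GW}=(-1)^{g_0-1-N\cdot L}\sum_{g\geq g_0}\mathrm{GW}_g(N)\,u^{2g-2}.\tag{16}$$

*Step 3: stable pairs.* We follow the method of Kool and Thomas [KT]. Work over a smooth connected neighbourhood $\mathcal H^\circ\subset\mathcal H$ of $\mathbb P^\delta$ in which all curves are reduced.

The support of a fixed pair $\mathcal O_X\to F$ over $\mathcal H^\circ$ is Cohen–Macaulay and generically reduced. It is therefore a reduced curve $C$ in the zero section, and $F$ has weight zero. The same holds in families, because the weight spaces of a flat family are flat. By [PT, Appendix B], the fixed locus with $\chi(F)=n+1-p_a$ is thus $\operatorname{Hilb}^n(\mathcal C/\mathcal H^\circ)$. If the pair corresponds to $Z\subset C$, then

$$J:=[\mathcal O_S]-[F]=I_Z^\vee(-C),$$

where the dual is derived [KT, Appendix A].

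Write $\langle-,-\rangle$ for $R\operatorname{Hom}$ on the surface, as a K-theory class on the fixed locus. The virtual tangent space relative to $B$ is $R\Gamma(F)+R\operatorname{Hom}_X(F,\mathcal O_X)-R\operatorname{Hom}_X(F,F)$. The Koszul resolution of the zero section turns this into

$$\langle\mathcal O,F\rangle-\langle F,F\rangle+\big(\langle J,JN\rangle-\langle\mathcal O,JN\rangle\big)\otimes\mathfrak t .$$

The fixed part has rank $n+1-p_a+L^2$. So the fixed locus has virtual dimension $n+\dim\mathcal H^\circ$. This is also its actual dimension, because $C^{[n]}$ has dimension $n$ for a reduced locally planar curve [BGS]. Its virtual class is therefore its fundamental class. The tautological section cutting it out is regular, so intersecting with $[\mathbb P^\delta]$ gives the class $e_\xi(L^{[n]})$ on $S^{[n]}\times\mathbb P^\delta$, where $\xi=c_1(\mathcal O(1))$.

Over $\mathbb P^\delta$ we have $\langle J,JN\rangle=R\Gamma(N)-T_N$. Serre duality gives

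$$\langle\mathcal O,JN\rangle=\big(R\Gamma(NL^{-1})-((LKN^{-1})^{[n]})^\vee\big)\otimes\mathcal O(-1).$$

So $-N^{\rm vir}$ has rank $n+p_a-1-N\cdot L$, and

$$\frac1{e(N^{\rm vir})}\bigg|_{t=-1}=(-1)^{n+p_a-1-N\cdot L}\,\frac{c(T_N^\vee)\,(1+\xi)^{\chi(NL^{-1})}}{e_{1+\xi}((LKN^{-1})^{[n]})}.$$

Since $L^2+N\cdot L-2\delta=2g_0-2+d$, Lemma 3 gives

$$Z_{PT}=(-1)^{N\cdot L}y^{1-p_a}\,[\xi^\delta]\,\mathsf P_N=(-1)^{N\cdot L}y^{1-p_a}(1-y)^{2g_0-2+d}\,\mathsf R^\delta_N(y).\tag{17}$$

*Step 4: removing the twist.* Insert (16) and (17) into the correspondence, and use $y^{-1/2}-y^{1/2}=-2i\sin(u/2)$. We obtain

$$\sum_{g\ge g_0}\mathrm{GW}_g(N)\,u^{2g-2g_0}=e^{-i\delta u}\,\mathsf R^\delta_N(e^{iu})\Big(\frac{\sin(u/2)}{u/2}\Big)^{2g_0-2+d}\tag{18}$$

for $N=\mathcal A^k$ and all large $k$.

By Grothendieck–Riemann–Roch, each $\mathrm{GW}_g(\mathcal A^k)$ is a polynomial in $k\in\mathbb Z$. The same is true of each coefficient of $\mathsf P_{\mathcal A^k}$, and hence of each coefficient of $\mathsf R^\delta_{\mathcal A^k}$. By Lemma 3, the degree of $\mathsf R^\delta_{\mathcal A^k}$ is at most $2\delta$ for every $k$.

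So each coefficient of a power of $u$ on either side of (18) is a polynomial in $k$, and (18) holds at $k=0$. By (15), this is Theorem A for $D=\emptyset$. ∎

For toric $S$ one can take $N=\mathcal O$ throughout and replace Step 1 by the equivariant toric correspondence [PP]. So Theorems B and C do not depend on [Pa].

## 6. Adding the boundary

Let $\mathbb E$ be the Hodge bundle. Let $\beta\neq0$ be a curve class on $S$. Let $\mathcal U\subset\mathcal H$ be the open set of divisors containing no $D_i$ with $-K\cdot D_i\le1$.

**Proposition 5.** *For connected domains of genus $g$ and class $\beta$, the restriction to $\mathcal U$ of*

$$\operatorname{div}_*\big(c(\mathbb E^\vee)\cap[\overline M_g]^{\rm vir}\big)$$

*is the same for ordinary stable maps to $S$ and for stable log maps to $(S,D)$ with unordered contact points of order one.*

Numerical versions for certain toric surfaces appear in [AB, DN]. The disconnected moduli spaces are unions of products of connected ones, modulo permutations, and $c(\mathbb E^\vee)$ is multiplicative. Since $\mathbb P^\delta\subset\mathcal U$, the proposition completes the proof of Theorem A.

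We use the following results of Abramovich, Chen, Gross and Siebert on a projective log smooth degeneration.

* **Decomposition** [ACGS1]. The virtual class of the special fibre is the sum of the classes $\frac{m_\tau}{|\operatorname{Aut}\tau|}[M(\tau)]^{\rm vir}$. Here $\tau$ runs over rigid tropical curves decorated with genera and classes, and $m_\tau$ is the least positive integer that scales $\tau$ to an integral tropical curve.
* **Splitting** [ACGS2, §5]. The class $[M(\tau)]^{\rm vir}$ is a virtual pull-back from $\mathfrak M^{\rm ev}(\tau)$. This is the stack of maps to the Artin fan, with chosen nodes and legs lifted to the target. Cutting edges of $\tau$ into pieces $\tau_\nu$ gives a finite representable map $\mathfrak M^{\rm ev}(\tau)\to\prod\mathfrak M^{\rm ev}(\tau_\nu)$. Its base change to $\prod M(\tau_\nu)$ is $M(\tau)$, compatibly with obstruction theories.
* **Structure** [ACGS2, §3]. The spaces $M(\tau_\nu)$ are proper. For a realizable type, $\mathfrak M^{\rm ev}$ is pure-dimensional, and maps of exactly that type are dense.

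*Proof.* *Step 1: the degeneration.* Let $\mathfrak X\to\mathbb A^1$ be the fibre product over $S\times\mathbb A^1$ of the blow-ups along the $D_i\times\{0\}$. Its special fibre consists of $S$, a ruled surface over each $D_i$, and a copy of $\mathbb P^1\times\mathbb P^1$ over each node of $D$. There is a projection $\rho\colon\mathfrak X\to S$. Give $\mathfrak X$ the divisorial log structure of either

(a) the special fibre, or

(b) the special fibre together with the strict transform of $D\times\mathbb A^1$.

Both are log smooth over $\mathbb A^1$, with general fibres $S$ and $(S,D)$ respectively. They agree near the component $S$ of the special fibre.

Let $x_i$ be the coordinates on the cone complex of $(S,D)$. In case (b), the tropical target is this complex subdivided along the loci $x_i=1$. In case (a), it is the part where all $x_i\le1$. The origin corresponds to the component $S$. We define div by means of $\rho$, and apply deformation invariance and the decomposition formula in both cases at once.

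*Step 2: splitting.* Fix a rigid $\tau$, and call its vertices at the origin *central*. A rigid curve has no contracted edge, so no edge joins two central vertices. Cut the $k$ edges adjacent to central vertices. Call the remaining connected pieces *outer*. Let the $j$-th outer piece have genus $g_j$ and $k_j$ cut edges, so that $\sum k_j=k$.

Let $\beta_c$ be the total class of the central vertices. Each cut edge leaves the origin with a nonzero integral slope having nonnegative coordinates. By balancing, the $i$-th coordinates of these slopes sum to $D_i\cdot\beta_c$. Hence $k\le D\cdot\beta_c$, with equality only if every slope is a unit coordinate vector.

Let $\varepsilon\colon M_c\to\mathfrak M_c$ be the product of the maps $M(\tau_\nu)\to\mathfrak M^{\rm ev}(\tau_\nu)$ over the central vertices. Let $M_o\to\mathfrak M_o$ be the product over the outer pieces. The outer pieces project into $D$, so their image divisor $\sum n_iD_i$ is locally constant on $M_o$. We treat each of its values separately. We may assume $-K\cdot D_i\ge2$ whenever $n_i>0$, since otherwise the image of div misses $\mathcal U$. The map div now factors through $M_c$.

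Put $\mathfrak N=\mathfrak M^{\rm ev}(\tau)\times_{\mathfrak M_o}M_o$, with its virtual class. The projection $p\colon\mathfrak N\to\mathfrak M_c$ is proper and of Deligne–Mumford type, and $M(\tau)=M_c\times_{\mathfrak M_c}\mathfrak N$.

On $M(\tau)$, the class $c(\mathbb E^\vee)$ is the product of the corresponding classes of the pieces [B1, §3]. Let $\alpha$ be a homogeneous term of the outer factor, so $\deg\alpha\le\sum g_j$. Virtual pull-back commutes with proper push-forward (for Artin stacks, see [BS, Appendix B]). So the push-forward of $\alpha\cap[M(\tau)]^{\rm vir}$ to $M_c$ is

$$\varepsilon^!\,p_*\big(\alpha\cap[\mathfrak N]^{\rm vir}\big).\tag{19}$$

*Step 3: a dimension count.* In both cases, $M(\tau)$ has virtual dimension $g-1-K\cdot\beta$. A central vertex $v$ of valence $k_v$ has virtual dimension $g_v-1+k_v-(K+D)\cdot\beta_v$. Also

$$g-1=\sum_v(g_v-1)+\sum_j(g_j-1)+k .$$

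It follows that

$$\operatorname{vdim}\mathfrak N-\dim\mathfrak M_c=\sum_jg_j+\sum_j(k_j-1)+(D\cdot\beta_c-k)+\sum_in_i(-K\cdot D_i).$$

If this number exceeds $\deg\alpha$, then (19) vanishes. This happens when there is no central vertex, because the last three terms then sum to $-1-K\cdot\beta\ge1$. Otherwise those three terms are nonnegative. So (19) can be nonzero only if all of the following hold:

* every $k_j$ equals $1$;
* every slope is a unit coordinate vector;
* $\rho$ contracts every outer piece;
* $\alpha=\pm\prod_j\lambda_{g_j}$.

In that case $p_*(\alpha\cap[\mathfrak N]^{\rm vir})$ has top dimension. It can therefore be computed over any dense open subset of $\mathfrak M_c$.

*Step 4: the remaining types.* Take the dense open subset where each attaching point is a general point of some $D_i$. Over it, each outer piece lies in a single fibre of the ruled surface over $D_i$. Its tropical image therefore lies in the $i$-th ray. By rigidity, the piece is a single vertex at $x_i=1$. By balancing, it has degree one over the fibre, and in case (b) it carries one contact point.

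After shrinking the open set, we may assume that the ruled surface and $T_{D_i}$ are trivial over the attaching points. The direction along $D_i$ contributes an obstruction summand $\mathbb E_j^\vee$. So the virtual class is divisible by $\lambda_{g_j}$. Mumford's relation gives $\lambda_{g_j}^2=0$ for $g_j>0$, so only types with all $g_j=0$ contribute.

Each outer piece is then an unobstructed isomorphism onto its fibre. A node of contact order one along a smooth divisor has exactly one logarithmic gluing [B1, §7.2]. So $p$ has degree one, and $m_\tau=1$.

Since $\tau$ is connected, it is a star. It has one central vertex, of genus $g$ and class $\beta$, with $d_i=D_i\cdot\beta$ leaves in direction $i$. The space $M_c$ is the same in cases (a) and (b). In case (a), we divide by $|\operatorname{Aut}\tau|=\prod d_i!$. In case (b) with labelled contact points there are no automorphisms, and forgetting the labels divides by $\prod d_i!$. The two answers agree. (If some $d_i<0$, there is no such star and both are zero.) ∎

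## 7. Proof of Theorem C

Let $D$ be the toric boundary. Since $L$ is nef, its higher cohomology vanishes. So $\mathbb P^\delta$ is regular, and the number of points is

$$m=\dim|L|-\delta=g_0-1-K\cdot L .$$

We have $-K\cdot D_i=D_i^2+2$, so Theorem A applies to $(S,D)$.

Expand its left side as a sum of products of connected invariants, with classes $\beta_j$ and with $m_j$ of the points. Put $g_j=m_j+1+K\cdot\beta_j$. Then $\sum(g_j-1)=g_0-1$. For dimension reasons, the $j$-th factor in genus $g$ receives the insertion $(-1)^{g-g_j}\lambda_{g-g_j}$.

If $g_j<0$, this class is zero, and there is no corresponding tropical curve. If $g_j\ge0$, the factor is computed by (1), since log invariants are unchanged by toric blow-ups [AW]. Labelling the contact points and the tropical ends multiplies both sides of (1) by the same number. Multiplying over components and summing gives

$$\sum_g\mathrm{GW}_g\,u^{2g-2-K\cdot L}=\mathrm{BG}_\delta(e^{iu})\,\big(2\sin\tfrac u2\big)^{2g_0-2-K\cdot L}.$$

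Comparison with Theorem A gives $\mathrm{BG}_\delta=\mathrm{GS}_\delta$.

The hypothesis for $\delta$-very ample $L$ was checked after Theorem A. On $\mathbb P^2$ there are no negative curves. Curves of degree $d$ containing a double curve of degree $e$, with $1\le e\le d/2$, have codimension $e(4d-5e+3)/2\ge2d-1$. So a general $\mathbb P^\delta$ avoids them when $\delta\le2d-2$. ∎
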